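\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\curl}{\nabla\times}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tB}{\widetilde B}
\newcommand{\tJ}{\widetilde J}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\step}[1]{\smallskip\noindent{\it #1}\ }
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\title{The sharp threshold for uniqueness in Hall-magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the viscous, resistive Hall-MHD system is locally well-posed for every bounded, uniformly continuous magnetic field. On the other hand, without any forcing, a fluid at rest and a bounded magnetic field with one point of discontinuity can generate a continuum of Leray--Hopf solutions, each smooth for small positive times. This field lies in $H^s$ for all $s<3/2$, so the known exponent $3/2$ is optimal. We also obtain a blow-up criterion without derivatives, and norm inflation in $BMO$.
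\end{abstract}

\noindent{\bf Key words:} Hall-MHD, well-posedness, non-uniqueness, critical spaces

\medskip\noindent{\bf AMS Subject classification:} 35Q35, 35A02, 35K59, 76W05

\section{Introduction}

This paper determines how much regularity the magnetic field must have for the incompressible resistive Hall-MHD system to be well-posed. Chae, Degond and Liu \cite{CDL} constructed local solutions for data in $H^m$, $m>5/2$, and gave a blow-up criterion, later refined in \cite{CL}. The Hall term is invariant under $B(x,t)\mapsto B(\lambda x,\lambda^2t)$, which suggests $H^{3/2}$ and $L^\infty$ as limiting spaces. In the viscous case, Dai \cite{Dai1} reached all exponents above $3/2$, and Zhang \cite{Zh} reached $H^{3/2}$. Danchin and Tan \cite{DT1,DT2} treated data with $u_0$, $B_0$ and $\curl B_0$ in critical Besov spaces; see also \cite{LT,FS}. Outside the $L^2$ scale, these last results require a small current. Fujii \cite{Fu} obtained global solutions for bounded $B_0$, when $u_0,B_0\in\dot B^{3/p-1}_{p,\infty}$ with $3<p<\infty$ and weaker critical norms are small.

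To our knowledge, it was not known whether uniqueness of smooth solutions can fail because the initial magnetic field is rough. Convex integration gives non-unique weak solutions \cite{Dai2,Dai3}, but these are not smooth. For the Navier--Stokes equations, Jia and \v Sver\'ak \cite{JS} showed how an unstable self-similar solution leads to non-uniqueness. This was carried out with a force by Albritton, Bru\'e and Colombo \cite{ABC}, and without force, with computer assistance, by Hou, Wang and Yang \cite{HWY}. Other constructions are in \cite{CP,HQSZ} and, for MHD without Hall term, in \cite{Dai4}. The Navier--Stokes examples solve Hall-MHD with $B=0$. They rest on a singular velocity and say nothing about the magnetic threshold.

Our results are stated in section \ref{sec:main}. Theorem \ref{thm:wp} gives local well-posedness for bounded, uniformly continuous fields of any size, with velocity in the Koch--Tataru class, and a blow-up criterion. Theorem \ref{thm:nu}, the main result, shows that uniqueness fails for a bounded field with one discontinuity, and hence in $H^s$ for every $s<3/2$. Theorem \ref{thm:infl} shows that $L^\infty$ cannot be replaced by $BMO$.

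The passage from instability to non-uniqueness follows the strategy of \cite{JS,ABC}. The main new point is the instability, which we prove by hand. A field $h_1(r)e_\theta+h_2(r)e_3$ evolves by the heat equation whatever its size, so we can use $h_2$ as a control. Most of the time, the electron flow induced by $h_2$ is so fast that it decouples the perturbation. During short windows this flow is moderate. The magnetic core then drifts rigidly and carries the axial field with it, which amplifies the perturbation by an arbitrarily large factor. The proofs occupy section \ref{sec:proof}.

\section{Statement of the main results}\label{sec:main}

We study in $\R^3$ the system
\begin{align}
&\partial_tu+u\cdot\nabla u+\nabla p=(\curl B)\times B+\nu\Delta u,\qquad \nabla\cdot u=0,\label{u}\\
&\partial_tB-\curl(u\times B)+\curl((\curl B)\times B)=\Delta B,\qquad \nabla\cdot B=0.\label{B}
\end{align}
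Equation \eqref{B} alone, with $u=0$, is called electron MHD. All data are divergence free. Solutions are understood in the Duhamel sense. The nonlinearity of \eqref{u} is written $\mathbb P\nabla\cdot(B\otimes B-u\otimes u)$, with $\mathbb P$ the Leray projector, and the Hall term is written $\curl\nabla\cdot(B\otimes B)$. We denote the $L^2$ norm by $\|\cdot\|$ and set
\begin{align*}
\|u\|_{X_T}&=\sup_{t\le T}\sqrt t\,\|u(t)\|_{L^\infty}+\sup_{x,\ R^2\le T}\Big(R^{-3}\int_0^{R^2}\!\!\int_{|y-x|<R}|u|^2\,dy\,dt\Big)^{1/2},\\
\|w\|_{Y_T}&=\sup_{t\le T}\big(\|w(t)\|_{L^\infty}+t^{1/4}[w(t)]_{C^{1/2}}\big).
\end{align*}
We write $u_0\in vmo^{-1}$ if $\|e^{\nu t\Delta}u_0\|_{X_T}\to0$ as $T\to0$. This class contains $L^3$, $L^\infty$, and $\dot B^{3/p-1}_{p,q}$ for $p,q<\infty$. A solution on $(0,T]$ is called \emph{regular} if $u\in X_T$, if $B$ and $\sqrt t\,\nabla B$ are bounded, and if, as $t\to0$, $\|u\|_{X_t}\to0$ and $B(t)\to B_0$ in $L^2_{loc}$.

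The first theorem is the local theory.

\begin{theorem}\label{thm:wp}
Let $\nu>0$ and $M\ge1$. There are positive constants $\e_0,\delta,c,C$, depending only on $\nu$ and $M$, with the following properties.
\begin{itemize}
\item[(i)] Suppose that $\|B_0\|_{L^\infty}\le M$ and
$$\e:=\sqrt T+\|e^{\nu t\Delta}u_0\|_{X_T}+\sup_{t\le T}\sqrt t\,\|\nabla e^{t\Delta}B_0\|_{L^\infty}\le\e_0 .$$
Then there is exactly one solution with $\|u\|_{X_T}+\|B-e^{t\Delta}B_0\|_{Y_T}\le\delta$, and this quantity is at most $C\e$. The solution is smooth for $t>0$. It is a Lipschitz function of $e^{\nu t\Delta}u_0\in X_T$ and $B_0\in L^\infty$.
\item[(ii)] If $u_0\in vmo^{-1}$ and $B_0$ is bounded and uniformly continuous, then a regular solution exists on some interval, and regular solutions are unique. Every regular solution, whatever its data, is smooth for $t>0$.
\item[(iii)] Suppose that an $H^m$ solution, $m\ge3$, first blows up at $T^*<\infty$. Then, at every time $t\in(T^*-c,T^*)$ at which $\|B(t)\|_{L^\infty}\le M$,
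$$\sqrt{T^*-t}\,\|u(t)\|_{L^\infty}+\sup_{|x-y|^2\le T^*-t}|B(x,t)-B(y,t)|\ge c .$$
\end{itemize}
\end{theorem}

\noindent No decay at infinity is required. Part (ii) covers every $B_0\in\dot B^{3/p}_{p,1}$, $p<\infty$, with no smallness of the current. It does not cover the unbounded fields in $H^{3/2}$ allowed in \cite{Zh}. By (iii), if $u\in L^2(0,T^*;L^\infty)$, then blow-up forces $B$ to lose its modulus of continuity.

It is natural to ask whether (ii) holds for all bounded fields. The answer is no.

\begin{theorem}\label{thm:nu}
There is a compactly supported, divergence-free field $B_0$, smooth away from the origin, with
\begin{equation}\label{symb}
|\nabla^jB_0(x)|\le C_j|x|^{-j}\qquad(j\ge0),
\end{equation}
and with the following property. For every $\nu>0$ there is $T>0$ such that \eqref{u}--\eqref{B} with data $(0,B_0)$ has a family of regular solutions $(u^\tau,B^\tau)$, $|\tau|\le1$, on $(0,T]$. No two of them agree on any interval $(0,T']$. They all satisfy the energy equality, and
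$$u^\tau,B^\tau\in C([0,T];H^s)\cap L^2(0,T;H^{s+1})\qquad\text{for every }s<3/2 .$$
The same holds for electron MHD.
\end{theorem}

\noindent These solutions extend to global Leray--Hopf solutions by \cite[Theorem 2.1]{CDL}. In contrast, for $u_0\in H^1$ and $B_0\in H^{3/2}$, Leray--Hopf solutions are unique for a short time, by \cite[Theorem 1.1]{Zh} and the weak-strong uniqueness theorem of \cite{DT2}. Thus \emph{short-time uniqueness holds for all $u_0\in H^1$, $B_0\in H^s$ if and only if $s\ge3/2$}. By \eqref{symb}, our field even belongs to the critical space $B^{3/2}_{2,\infty}$.

The last theorem concerns the hypothesis of boundedness.

\begin{theorem}\label{thm:infl}
Let $\nu\ge0$, $p\in[1,\infty]\setminus\{2\}$ and $q\in(1,\infty]$. For every $\e>0$ there is a divergence-free Schwartz field $B_0$ with
$$\|B_0\|_{\dot B^{3/p-1}_{p,q}}+\|B_0\|_{\dot B^{3/p}_{p,q}}<\e$$
such that the smooth solution with data $(0,B_0)$ satisfies $\|B(t)\|_{\dot B^{3/p}_{p,\infty}}>1/\e$ at some time $t<\e$. If $p>2$, we can also require $\|B(t)\|_{\dot B^0_{\infty,\infty}}>1/\e$.
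\end{theorem}

\noindent The excluded cases are $q=1$ and $p=2$. These are the two families for which Danchin and Tan \cite{DT1} proved small-data well-posedness (with $p<\infty$ in the first and $\nu=1$ in the second). Taking $2<p<\infty$ shows that there is no Koch--Tataru estimate for $(u_0,B_0,\curl B_0)$ small in $BMO^{-1}$.

Theorems \ref{thm:wp} and \ref{thm:nu} do not treat $\nu=0$. We also leave open whether smooth data can blow up in finite time.

\section{Proofs of the main results}\label{sec:proof}

We use two known results. First, for $\nu\ge0$ and $m\ge3$, data in $H^m$ generate a unique local $H^m$ solution, which persists as long as $u,B,\nabla u,\nabla B$ are bounded \cite[Theorem 2.2]{CDL}. Second, by \cite{KT},
\begin{equation}\label{KT}
\Big\|\int_0^te^{\nu(t-s)\Delta}\mathbb P\nabla\cdot(f\otimes g)\,ds\Big\|_{X_T}\le C_\nu\|f\|_{X_T}\|g\|_{X_T}.
\end{equation}
We begin with the linear estimate behind Theorem \ref{thm:wp}. Let $H(f,g)=\curl\nabla\cdot(f\otimes g+g\otimes f)$.

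\begin{lemma}\label{lem:sch}
Suppose that $|b|\le M$ and $\sqrt t\,|\nabla b|+t|\partial_tb|\le\e$ for $0<t\le T$, with $\e$ small in terms of $M$. Then
$$\partial_tw-\Delta w+H(b,w)=\curl(\nabla\cdot F+G),\qquad w(0)=0,$$
has a unique solution in $Y_T$, and $\|w\|_{Y_T}\le C_M(\|F\|_{Y_T}+\|\sqrt t\,G\|_{L^\infty})$.
\end{lemma}

\pf{Proof.} Let $w\in Y_T$ be a solution; it is divergence free. By translation and scaling, it suffices to bound $w(0,1)$ and $w(h,1)-w(0,1)$ for $|h|\le1$. Put $b_0=b(0,1)$, so that $H(b_0,w)=(b_0\cdot\nabla)\curl w$. The fundamental solution $\Gamma$ of $\partial_t-\Delta+(b_0\cdot\nabla)\curl$ has symbol $e^{-t|\xi|^2}\exp(t(b_0\cdot\xi)\,\xi\times)$, and the second factor is a rotation. Hence $\Gamma(x,t)=t^{-3/2}\Gamma(x/\sqrt t,1)$, with $\Gamma(\cdot,1)$ in a bounded set of Schwartz functions. We have
$$w(1)=\int_0^1\Gamma(1-s)*\curl(\nabla\cdot\widetilde F+G)\,ds,\qquad \widetilde F=F-(b-b_0)\otimes w-w\otimes(b-b_0).$$
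Let $K=\|F\|_{Y_T}+\e\|w\|_{Y_T}+\|\sqrt t\,G\|_{L^\infty}$. We use $|b(x,s)-b_0|\le\e(|\log s|+|x|)$, together with the bound on $\nabla b$ when $|x-y|\le\sqrt s$. This gives
$$|\widetilde F(x,s)-\widetilde F(y,s)|\le CKs^{-1/4}(1+|\log s|)(1+|x|+|y|)\,|x-y|^{1/2}.$$
Derivatives of $\Gamma$ have mean zero. So for $|x|\le1$ and $j=0,1$, the $j$-th derivative of the integrand is bounded by
$$CK(1-s)^{-3/4-j/2}s^{-1/2}.$$
To estimate the difference, use $j=0$ when $1-s<|h|^2$ and $j=1$ otherwise. We obtain $|w(0,1)|+|h|^{-1/2}|w(h,1)-w(0,1)|\le CK$. Taking the supremum and absorbing $\e\|w\|_{Y_T}$ proves the estimate.

For $b=0$, the same computation shows that the Duhamel integral lies in $Y_T$. In particular, $\mathcal Kw=\int_0^te^{(t-s)\Delta}H(b,w)\,ds$ is bounded on $Y_T$. If $(I+\theta\mathcal K)w=g$ with $0\le\theta\le1$, then $w-g$ solves our problem with coefficient $\theta b$, $F=-\theta(b\otimes g+g\otimes b)$ and $G=0$. Thus $\|w\|_{Y_T}\le C\|g\|_{Y_T}$, and $I+\mathcal K$ is invertible by the method of continuity. \done

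\pf{Proof of Theorem \ref{thm:wp}.} (i) The field $b=e^{t\Delta}B_0$ satisfies the hypotheses of Lemma \ref{lem:sch} with $C\e$. Write $B=b+w$ with $\|w\|_{Y_T}\le1$. Since $\|B\|_{X_T}\le C\sqrt T$, estimate \eqref{KT} gives a unique small solution $u=u[w]$ of \eqref{u}. It satisfies $\|u\|_{X_T}\le C\e$ and is Lipschitz in $w$ with constant $CT$. Equation \eqref{B} becomes
$$\partial_tw-\Delta w+H(b,w)=\curl\big(-\nabla\cdot(w\otimes w)-b\cdot\nabla b+u[w]\times B\big).$$
By Lemma \ref{lem:sch}, the associated map on $Y_T$ has size $C(\e+\|w\|_{Y_T}^2)$ and Lipschitz constant $C(\e+\|w\|_{Y_T})$. It is a contraction on a small ball. This gives existence, uniqueness and Lipschitz dependence, and the fixed point depends smoothly on $u_0$.

For smoothness we use a parameter argument, as in \cite{KL}. The pair $u(x+ta,t)-a$, $B(x+ta,t)$ is a solution with data $(u_0-a,B_0)$. If $|a|\sqrt T$ is small, it lies in the ball of uniqueness, so it depends smoothly on $a\in\R^3$. Differentiating at $a=0$ shows that all space derivatives of $u$ and $B$ are bounded away from $t=0$, and that $T\|\nabla B(T)\|_{L^\infty}\le C\sqrt T$. The same holds with any smaller $T$.

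(ii) Here $\e\to0$ as $T\to0$, so (i) gives a regular solution. Conversely, let $(u,B)$ be regular. Fix $x_0$ and $\tau$, and put $b_0=B_0(x_0)$ and $\phi=\exp(-\langle(x-x_0)/\sqrt\tau\rangle)$, where $\langle x\rangle=(1+|x|^2)^{1/2}$. Test \eqref{B} with $\phi(B-b_0)$. The top-order part of the Hall term cancels and $B$ is bounded, so
$$\frac d{dt}\int|B-b_0|^2\phi\le\frac C\tau\int|B-b_0|^2\phi+C\int|u|^2\phi .$$
Hence $\tau^{-3/2}\int|B(\tau)-b_0|^2\phi\to0$ as $\tau\to0$, uniformly in $x_0$. As $\sqrt t\,\nabla B$ is bounded, we get $\|B(\tau)-B_0\|_{L^\infty}\to0$, and then $\|B-b\|_{Y_\tau}\to0$ by interpolation. So $(u,B)$ is the solution of (i) for a short time. At any positive time, a regular solution has $u$ bounded and $B$ bounded and Lipschitz, and the argument can be restarted there. This gives uniqueness and smoothness.

(iii) If the inequality fails at time $t$, then (i) applies to the data $(u(t),B(t))$ with $T=2(T^*-t)$. By (ii), the resulting solution coincides with $(u,B)$ before $T^*$. Then $u,B,\nabla u,\nabla B$ stay bounded up to $T^*$, a contradiction. \done

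We turn to Theorem \ref{thm:nu}. The linearization of electron MHD at $B$ is $\partial_tw=\cL_Bw$, where
$$\cL_Bw=\Delta w-\curl\big((\curl w)\times B+(\curl B)\times w\big).$$
We let $\cL_B$ act on all vector fields. The divergence of a solution solves the heat equation. The term containing $(\curl w)\times B$ is skew-symmetric, so the usual energy theory of parabolic systems applies when $B$ and its gradient are bounded.

Let $E=E(\R^n)$ be the Hilbert space with norm $\|f\|_E=\|e^{\langle x\rangle}f\|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{dil}
\|f(2\,\cdot)\|_E^2\le C\|f\|\,\|f\|_E .
\end{equation}
Consequently, if $f_k\rightharpoonup f$ and $f_k$ is bounded in $E\cap H^1$, then $f_k(2\,\cdot)\to f(2\,\cdot)$ in $E$. We combine this with an elementary fact.

\begin{lemma}\label{lem:cpt}
Let $\cM_k,\cM$ be bounded operators on a Hilbert space, such that $f_k\rightharpoonup f$ implies $\cM_kf_k\to\cM f$. Then $\cM$ is compact and $\|\cM_k-\cM\|\to0$. Every nonzero eigenvalue of $\cM$ is a limit of eigenvalues of $\cM_k$.
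\end{lemma}

\pf{Proof.} If $f_j\rightharpoonup0$, choose $k_j\uparrow\infty$ with $\|(\cM_{k_j}-\cM)f_j\|\le1/j$. Then $\cM f_j\to0$, so $\cM$ is compact. Hence $(\cM_k-\cM)f_k\to0$ for every bounded sequence $f_k$, which is norm convergence. The last claim follows from the convergence of Riesz projections of finite rank. \done

The next proposition is the heart of the paper. We write $x=(x',x_3)$ and $r=|x'|$.

\begin{proposition}\label{prop:planar}
There are real trigonometric polynomials $h_1,h_2$ in $\log r$, with $h_i(2r)=h_i(r)$, for which the following holds. Let $\bar B=e^{t\Delta}(h_1e_\theta+h_2e_3)$. Then $\partial_tw=\cL_{\bar B}w$ has a nonzero complex solution, independent of $x_3$, with
$$w(\cdot,1)\in E(\R^2),\qquad w(2x,4t)=\lambda w(x,t),\qquad|\lambda|>16 .$$
\end{proposition}

\pf{Proof.} \step{Step 1: reduction to a radial system.} For $B=(\nabla^\perp a,\beta)$ independent of $x_3$, with $\nabla^\perp=(-\partial_2,\partial_1)$, electron MHD reads
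$$\partial_ta+\nabla^\perp\beta\cdot\nabla a=\Delta a,\qquad\partial_t\beta+\nabla^\perp a\cdot\nabla\Delta a=\Delta\beta .$$
Any pair $\bar a,\bar\beta$ of radial solutions of the heat equation is a solution. We shall choose them with $\bar a(2x',4t)=2\bar a(x',t)$ and $\bar\beta(2x',4t)=\bar\beta(x',t)$. The functions $\Omega=r^{-1}\partial_r\bar a$ and $V=r^{-1}\partial_r\bar\beta$, regarded as radial functions on $\R^4$, solve the heat equation there. For perturbations $a=(x_1+ix_2)\psi(r,t)$ and $\beta=(x_1+ix_2)q(r,t)$, the linearized equations become, on $\R^4$,
$$\partial_t\psi=\Delta\psi-iV\psi+i\Omega q,\qquad\partial_tq=\Delta q-i(\Omega\Delta\psi-\psi\Delta\Omega).$$
We take $q=\nabla\cdot\chi$, with $\chi$ a radial vector field on $\R^4$. It is then enough to solve
\begin{equation}\label{red}
\partial_t\psi=\Delta\psi-iV\psi+i\Omega\nabla\cdot\chi,\qquad\partial_t\chi=\Delta\chi-i(\Omega\nabla\psi-\psi\nabla\Omega).
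\end{equation}
Let $Z=(\psi,\chi)$. In the energy identity, $V$ drops out. The first-order terms combine to $\mathrm{Re}\,i\Omega\nabla\cdot(\chi\bar\psi)$, which we integrate by parts. Thus
\begin{equation}\label{en}
\frac d{dt}\|Z\|_E^2+\|\nabla Z\|_E^2\le C(1+\|\Omega\|_{W^{1,\infty}})\|Z\|_E^2,\qquad\text{uniformly in }V .
\end{equation}
Let $\cM Z(1)=Z(2\,\cdot,4)$, acting on radial pairs in $E(\R^4)$. An eigenvector of $\cM$ with eigenvalue $\lambda\neq0$ extends by scaling to a solution of \eqref{red} for all $t>0$. By parabolic regularity, its derivatives also lie in $E$. The corresponding field $w=(\nabla^\perp a,\beta)$ is nonzero and has the required form. So we need an eigenvalue of $\cM$ with $|\lambda|>16$.

\step{Step 2: choice of $\bar a$.} Let $\kappa=2\pi/\log2$ and $F(r)=r^{-1}\partial_r\,e^{\Delta}|x'|^{1+i\kappa}$. By self-similarity,
$$F''+\Big(\frac3r+\frac r2\Big)F'=\frac{-1+i\kappa}2F .$$
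As $F$ is regular at the origin and nontrivial, $F(0)\neq0$. For a large parameter $A$, set
$$\bar a=A\,\mathrm{Re}\big(F(0)^{-1}e^{t\Delta}|x'|^{1+i\kappa}\big),\qquad\Omega(\cdot,1)=A\Omega_0,\qquad\Omega_0=\mathrm{Re}\,(F/F(0)).$$
Since $F\sim(1+i\kappa)r^{-1+i\kappa}$ at infinity, $\Omega_0$ has a first zero $r_0>0$. The identity $(r^3e^{r^2/4}\,\mathrm{Im}\,\bar FF')'=\frac\kappa2r^3e^{r^2/4}|F|^2$ gives $\mathrm{Im}\,\bar FF'>0$ for $r>0$, so this zero is simple. Let $D\subset\R^4$ be the ball of radius $r_0$. Since $\Omega_0\ge c\,\mathrm{dist}(\cdot,\partial D)$ in $D$, the Hardy--Poincar\'e inequality gives
\begin{equation}\label{poi}
\|\xi-\xi_D\|_{L^2(D)}\le C\|\Omega_0\nabla\xi\|_{L^2(D)},
\end{equation}
where $\xi_D$ is the mean of $\xi$ over $D$. Fix a nonzero, radially nonincreasing $\eta\in C_0^\infty(D)$, and put $V_0=\nabla\cdot(\Omega_0^2\nabla\eta)$.

\step{Step 3: growth without resistivity.} Consider the symmetric hyperbolic system
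\begin{equation}\label{ideal}
\partial_s\psi=-iV_0\psi+i\Omega_0\nabla\cdot\chi,\qquad\partial_s\chi=-i(\Omega_0\nabla\psi-\psi\nabla\Omega_0).
\end{equation}
It is well-posed in $E$ and in every $H^m$, and its $L^2$ weak solutions are unique. Take data $(0,\chi_0)$ in all $H^m$, and put $q=\nabla\cdot\chi$, $q_0=q(0)$. Define $\xi$ by $\partial_s\xi=-iV_0\xi+iq$, $\xi(0)=0$. Then $\psi=\Omega_0\xi$, and
$$\partial_sq=-i\nabla\cdot(\Omega_0^2\nabla\xi),\qquad\partial_s^2\xi+iV_0\partial_s\xi=\nabla\cdot(\Omega_0^2\nabla\xi).$$
The second equation gives
\begin{equation}\label{cons}
\|\partial_s\xi\|^2+\|\Omega_0\nabla\xi\|^2=\|q_0\|^2 .
\end{equation}
The first shows that $P(q):=\int_Dq$ is conserved, because $\Omega_0=0$ on $\partial D$. It also gives $\frac d{ds}\int\eta q=-i\int V_0\xi$. Therefore
$$\frac d{ds}\Big(\int_D\xi-\int\eta q\Big)=iP(q_0).$$
By \eqref{poi} and \eqref{cons}, $q=V_0\xi-i\partial_s\xi=\xi_DV_0+O(\|q_0\|)$ in $L^2$. Put $\mu=|D|-\int\eta V_0=|D|+\|\Omega_0\nabla\eta\|^2>0$. Integrating in $s$ yields $\mu\xi_D=isP(q_0)+O(\|q_0\|)$. Hence
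\begin{equation}\label{drift}
q(s)=\frac{is}\mu P(q_0)V_0+O(\|q_0\|)\quad\text{in }L^2,\qquad\text{uniformly in }s\ge0 .
\end{equation}

For $S>0$, define an operator on $E$ by $\cM_\infty Z(0)=(0,(e^{3\Delta}\chi(S))(2\,\cdot))$, where $Z$ solves \eqref{ideal}. On the data above, it acts on $q_0$ by $\mathcal Nq_0=\mathcal Gq(S)$, where $\mathcal Gq=2(e^{3\Delta}q)(2\,\cdot)$. Let $g=\mathcal GV_0$; it is the divergence of a radial field in $E$ and in all $H^m$. The function $h=e^{3\Delta}\mathbf 1_{2D}$ is radial and strictly decreasing, so
$$P(g)=\frac18\int V_0h=-\frac18\int\Omega_0^2\nabla\eta\cdot\nabla h\ne0 .$$
By \eqref{drift}, $\mathcal Nq=iS\mu^{-1}P(q)g+O(\|q\|)$. For large $S$, $\mathcal N$ therefore preserves the cone $|P(g)|\,\|q\|\le2\|g\|\,|P(q)|$, and multiplies $|P(q)|$ there by at least $cS$. Thus $|P(\mathcal N^ng)|\ge(cS)^n|P(g)|$. As $\cM_\infty$ maps $E$ boundedly into $H^1$, its spectral radius is at least $cS$. We fix $S$ with $cS>16$.

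\step{Step 4: a short resistive window.} Let $A>S+2$, $t_*=1+S/A$ and $I=[1,t_*]$. Solve \eqref{red} on $I$ with $V=V^A:=Ae^{(t-1+1/A)\Delta}V_0$, and define
$$\cM_AZ(1)=\big(0,(e^{(4-t_*)\Delta}\chi(t_*))(2\,\cdot)\big).$$
Use the time $s=A(t-1)\in[0,S]$. Then the diffusion coefficient is $1/A$, and the other coefficients converge uniformly to those of \eqref{ideal} as $A\to\infty$. By \eqref{en}, the solutions are bounded in $E$ uniformly in $A$. So if the data converge weakly, the solutions converge weakly, at each $s$, to the solution of \eqref{ideal}. By \eqref{dil} and Lemma \ref{lem:cpt}, $\cM_\infty$ is compact and $\cM_A\to\cM_\infty$ in norm. We fix $A$ so that $\cM_A$ has an eigenvalue of modulus greater than $16$.

\step{Step 5: choice of $\bar\beta$.} Let $g(t)$ be of Gevrey class $3/2$ on $(0,\infty)$, with $g(4t)=g(t)$. Tychonoff's series \cite{Ty}
$$\mathcal Sg=\sum_{j\ge0}g^{(j)}(t)\frac{r^{2j}}{4^j(j!)^2}$$
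converges in $C^\infty_{loc}$ to a solution of the heat equation on $\R^2$, invariant under $(r,t)\mapsto(2r,4t)$. This solution need not be bounded, but it can be approximated by bounded ones. Indeed, in the variables $r/\sqrt t$ and $\log t$ it is periodic in the second, and its Fourier series converges in $C^\infty_{loc}$. Each Fourier coefficient is a regular solution of a radial second-order equation, so it is determined by its value at $r=0$. Each term is therefore a multiple of $e^{t\Delta}r^{in\kappa}$, $n\in\mathbb Z$, a function which does not vanish at $r=0$. Thus $\mathcal Sg$ is a $C^\infty_{loc}$ limit of functions $e^{t\Delta}h_2$, with $h_2$ as in the statement.

We use two functions $g$. Let $\beta_0\in C_0^\infty(\R^2)$ be radial with $\partial_r\beta_0=rV_0$, and let $\beta^A=Ae^{(t-1+1/A)\Delta}\beta_0$. The function $\beta^A(0,t)$ is analytic near $I$. Multiplying it by a Gevrey cut-off and extending by $g(4t)=g(t)$, we get $g_0$ equal to it near $I$. Comparing Taylor series in $r$ gives $\mathcal Sg_0=\beta^A$ for $t\in I$. Next let $g_1=0$ on $I$ and $g_1=\exp(-((t-t_*)(4-t))^{-2})$ on $(t_*,4)$, extended in the same way. The function $Q=r^{-1}\partial_r\mathcal Sg_1=g_1'/2+g_1''r^2/16+\cdots$ vanishes for $t\in I$. For almost every $t\in(t_*,4)$ it is analytic and nonconstant in space.

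Approximating $\mathcal S(g_0+kg_1)$ as above, we obtain admissible functions $\bar\beta_k$ such that, locally uniformly,
$$V_k\to V^A\quad\text{on }\R^4\times I,\qquad V_k/k\to Q\quad\text{on }\R^4\times[1,4].$$

\step{Step 6: the limit $k\to\infty$.} Let $\cM^k$ be the operator $\cM$ for $\bar\beta_k$. By Lemma \ref{lem:cpt}, it remains to show that $Z_k(1)\rightharpoonup Z(1)$ implies $\cM^kZ_k(1)\to\cM_AZ(1)$. By \eqref{en}, $Z_k$ is bounded in $L^\infty(1,4;E)$ and $\nabla Z_k$ in $L^2(1,4;E)$. On $I$, $Z_k(t)$ converges weakly to the solution $Z(t)$ of Step 4.

On $(t_*,4)$ we show that the fast rotation kills $\psi_k$, in the spirit of \cite{CKRZ}. The function $\Phi_k(y,z,t)=\psi_k(y,t)\overline{\psi_k(z,t)}$ is bounded in $L^\infty_tL^2(\R^8)$. By \eqref{red}, $(V_k(y,t)-V_k(z,t))\Phi_k$ is bounded in the sense of distributions. Dividing by $k$, we see that every weak limit $\Phi$ satisfies $(Q(y,t)-Q(z,t))\Phi=0$. The factor is nonzero almost everywhere, so $\Phi=0$. Hence $\int_{t_*}^4|\langle\psi_k,\varphi\rangle|^2dt\to0$ for each $\varphi\in L^2$. Since $E\cap H^1$ embeds compactly in $L^2$, it follows that $\int_{t_*}^4\|\psi_k\|^2dt\to0$.

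Now integrate $\frac d{dt}\|\psi_k\|^2\le C\|\nabla\chi_k\|\,\|\psi_k\|$ from $t$ to $4$ and average over $t\in(t_*,4)$. This gives $\|\psi_k(4)\|\to0$. Finally, the source in the equation for $\chi_k$ is bounded in $L^2_{t,y}$ and tends weakly to zero on $(t_*,4)$. So $\chi_k(4)$ is bounded in $H^1$ and tends weakly to $e^{(4-t_*)\Delta}\chi(t_*)$. We conclude by \eqref{dil}. \done

The field $\bar B$ is singular along a whole line at $t=0$. We now replace it by a solution of finite energy which is singular at one point. For $m\ge2$, we use the norms $\|f\|_{m,t}=\sum_{j\le m}t^{j/2}\|\nabla^jf\|$ and
\begin{align*}
\|w\|_{\cX^m_\sigma}&=\sup_{t\le T}t^{-\sigma}\Big[\|w(t)\|_{m,t}+\Big(\int_{t/2}^t\|w(s)\|_{m+1,s}^2\frac{ds}s\Big)^{1/2}\Big],\\
\|f\|_{\cY^m_\sigma}&=\sup_{t\le T}t^{1-\sigma}\Big(\int_{t/2}^t\|f(s)\|_{m-1,s}^2\frac{ds}s\Big)^{1/2}.
\end{align*}
By scaling, $\|f\|_{L^\infty}\le Ct^{-3/4}\|f\|_{2,t}$ and $\|fg\|_{m,t}\le Ct^{-3/4}\|f\|_{m,t}\|g\|_{m,t}$. We call a field $m$-\emph{bounded} if $t^{j/2}\nabla^j$ of it is bounded for $j\le m+1$.

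\begin{lemma}\label{lem:duh}
Let $B$ be $m$-bounded. Suppose that the propagator of $\cL_B$ satisfies $\|U(t,s)\|\le C(t/s)^{\sigma_0}$ on an invariant closed subspace of $L^2$. Then, on that subspace and for $\sigma>\sigma_0$, the map $f\mapsto\int_0^tU(t,s)f(s)\,ds$ is bounded from $\cY^m_\sigma$ to $\cX^m_\sigma$, uniformly in $T$. The same holds for $\nu\Delta$, with $\sigma_0=0$. Moreover, for any $\sigma$, a solution of $\partial_tw=\cL_Bw$ with $\|w(t)\|=O(t^\sigma)$ lies in $\cX^m_\sigma$.
\end{lemma}

\pf{Proof.} Summing over dyadic time intervals gives $\|w(t)\|\le Ct^\sigma\|f\|_{\cY^m_\sigma}$. To estimate derivatives, rescale $t$ to $1$. On $[1/4,1]$ the coefficients are bounded, and the top-order Hall term cancels in each energy estimate. So for $j\le m$,
$$\frac d{dt}\|\nabla^jw\|^2+\|\nabla^{j+1}w\|^2\le C\|w\|_{H^j}^2+C\|f\|_{H^{m-1}}^2 .$$
Induction on $j$, with cut-offs in time, gives both claims. \done

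We shall twice look for a solution of the form $(u^\circ+v,B^\circ+w)$, with $u^\circ,B^\circ$ $m$-bounded. Apart from the residual of $(u^\circ,B^\circ)$, the equations are
\begin{equation}\label{pert}
\begin{aligned}
\partial_tv-\nu\Delta v&=\mathbb P\nabla\cdot(B^\circ\otimes w+w\otimes B^\circ+w\otimes w-u^\circ\otimes v-v\otimes u^\circ-v\otimes v),\\
\partial_tw-\cL_{B^\circ}w&=\curl(u^\circ\times w+v\times B^\circ+v\times w)-\curl((\curl w)\times w).
\end{aligned}
\end{equation}
By the product estimate, the terms on the right are bounded maps as follows:
\begin{equation}\label{maps}
\begin{aligned}
&\text{linear terms:}&&\cX^m_\sigma\to\cY^m_{\sigma+1/2},\\
&\text{the last term:}&&\cX^m_\sigma\times\cX^m_{\sigma'}\to\cY^m_{\sigma+\sigma'-3/4},\\
&\text{other quadratic terms:}&&\cX^m_\sigma\times\cX^m_{\sigma'}\to\cY^m_{\sigma+\sigma'-1/4}.
\end{aligned}
\end{equation}

Here are the data. Let $\vartheta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty]$. Let $\zeta\in C_0^\infty(\R^3)$ be radial and equal to $1$ on the unit ball. For a large parameter $\Lambda$, put $\Theta=\vartheta(\Lambda r/|x_3|)$, $\Psi=r^{-1}\int_0^rh_2(s)s\,ds$ and
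\begin{equation}\label{data}
B_0=\zeta\Theta h_1e_\theta+\curl(\zeta\Theta\Psi e_\theta).
\end{equation}
This field is axisymmetric and divergence free. It vanishes in the cone $\Lambda r<|x_3|$, and it equals $h_1e_\theta+h_2e_3$ where $\Lambda r>2|x_3|$ and $|x|<1$. With $\rho=r+|x_3|/\Lambda$, we have $|\nabla^jB_0|\le C_j\rho^{-j}$ uniformly in $\Lambda$. In particular \eqref{symb} holds. Let $\tB=e^{t\Delta}B_0$ and $\tJ=\curl\tB$.

\begin{proposition}\label{prop:base}
For $\Lambda$ large and $T\le T(\Lambda,\nu)$, there is a solution $(u^*,B^*)$ with data $(0,B_0)$ such that
$$\|u^*\|_{\cX^6_{3/4}}+\|B^*-\tB\|_{\cX^6_{3/4}}\le C\Lambda^{-1/4}.$$
Neither $C$ nor the lower bound on $\Lambda$ depends on $\nu$.
\end{proposition}

\pf{Proof.} Constants are independent of $\Lambda$, and $t$ is small in terms of $\Lambda$. Let $d=\rho+\sqrt t$.

\step{Step 1: bounds on $\tB$.} We claim that
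\begin{gather}
|\nabla^j\tB|\le C_jd^{-j},\qquad\sqrt t\,|\partial_3\tB|+t|\nabla\partial_3\tB|\le C/\Lambda,\label{b1}\\
\|d^{-1}\partial_3\tB\|+\|\nabla\partial_3\tB\|\le C\Lambda^{-1/2}t^{-1/4}.\label{b2}
\end{gather}
The first bound follows from those on $B_0$. Where $\rho\le\sqrt t$, put the derivatives on the heat kernel. Elsewhere, put them on $B_0$ in a ball of radius $c\rho$, and use Gaussian decay outside this ball.

Next, $\partial_3B_0=G+G'$. The field $G'\in C_0^\infty$ collects the terms with a derivative of $\zeta$, and is negligible for small $t$. The field $G$ is supported where $1\le\Lambda r/|x_3|\le2$, and $|G|+r|\nabla G|\le C/(\Lambda r)$. Since $e^{t\Delta}r^{-1}\le Ct^{-1/2}$, the rest of \eqref{b1} follows. Integration over the support of $G$ gives
$$\|G/d\|^2+\|\nabla(\vartheta(r/\sqrt t)G)\|^2\le\frac C{\Lambda^2}\int_\R\frac{dx_3}{(|x_3|/\Lambda+\sqrt t)^2}\le\frac C{\Lambda\sqrt t}.$$
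The operator $e^{t\Delta}$ is bounded on $L^2(d^{-2}dx)$, because $d(x)\le d(y)(1+2|x-y|/\sqrt t)$. On the support of $(1-\vartheta(r/\sqrt t))G$ we have $d\le C\sqrt t$, and for this part we put the gradient on the kernel. This proves \eqref{b2}.

\step{Step 2: the residual.} An axisymmetric divergence-free field $v$ satisfies $rv_r=-\int_0^r\partial_3v_3\,s\,ds$. As $d$ increases with $r$, Hardy's inequality gives
\begin{equation}\label{hardy}
\|v_r/r\|\le C\|\partial_3v\|,\qquad\|v_r/(rd)\|\le C\|d^{-1}\partial_3v\|.
\end{equation}
In cylindrical components, $\tJ_r=-\partial_3\tB_\theta$, and the residual $R=\curl(\tJ\times\tB)$ equals
$$R=\tB_r\partial_r\tJ-\tJ_r\partial_r\tB+\tB_3\partial_3\tJ-\tJ_3\partial_3\tB+r^{-1}(\tB_\theta\tJ_r-\tJ_\theta\tB_r)e_\theta .$$
Since $|\tB_\theta|/r\le|\nabla\tB|$ and $|\tJ_\theta|/r\le|\nabla\tJ|$, we have $|R|\le C(|\nabla\partial_3\tB|+d^{-1}|\partial_3\tB|+d^{-2}|\tB_r|)$. By \eqref{b2} and \eqref{hardy}, $\|R\|\le C\Lambda^{-1/2}t^{-1/4}$. Also \eqref{b1} gives $\|R\|_{20,t}\le C\|d^{-2}\|\le C\Lambda^{1/2}t^{-1/4}$. Interpolating,
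\begin{equation}\label{res}
\|R\|_{\cY^6_{3/4}}\le C\Lambda^{-1/4}.
\end{equation}

\step{Step 3: axisymmetric perturbations grow slowly.} We show that the propagator of $\cL_{\tB}$ satisfies $\|U(t,s)\|\le C(t/s)^{1/2}$ on axisymmetric divergence-free fields. For such a field $v$,
$$\langle\cL_{\tB}v,v\rangle=-\|\nabla v\|^2-\int\Big(v_r\partial_r\tJ\cdot v+v_3\partial_3\tJ\cdot v+\frac{v_\theta}r(\tJ_rv_\theta-\tJ_\theta v_r)\Big).$$
By \eqref{b1} and $|\tJ_r|/r\le|\nabla\partial_3\tB|$, the integral is at most $C\|v_r/d^2\|\,\|v\|+C(\Lambda t)^{-1}\|v\|^2$ in modulus. Let $k$ be the Fourier variable of $x_3$, and let $v^h$ be the part of $v$ with $\sqrt t\,|k|\ge\e$. Applying \eqref{hardy} to $v-v^h$ gives $t\|v_r/d^2\|\le C\e\|v\|+\|v^h\|$. For a fixed small $\e$ and large $\Lambda$, we obtain
$$\langle\cL_{\tB}v,v\rangle\le-\|\nabla v\|^2+\frac1{4t}\|v\|^2+\frac Kt\|v^h\|^2,$$
with $K$ independent of $\Lambda$.

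We remove the last term with a ghost weight, a device due to Alinhac \cite{Al}. Let $\mathfrak m(\xi)>0$ be smooth, even, nonincreasing in $|\xi|$ and constant for large $|\xi|$, with $-\xi\mathfrak m'\ge2K\mathfrak m$ for $\e\le|\xi|\le\sqrt{2K}$. Let $\mathfrak M$ be the multiplier $\mathfrak m(\sqrt t\,k)$. Given a solution $w$, put $v=\mathfrak Mw$. Then
$$\tfrac12\tfrac d{dt}\|v\|^2=\langle(\partial_t\mathfrak M)w,v\rangle+\langle\cL_{\tB}v,v\rangle+\langle[\mathfrak M,\cL_{\tB}]w,v\rangle .$$
The first term absorbs the part of $Kt^{-1}\|v^h\|^2$ with $\sqrt t\,|k|\le\sqrt{2K}$, and $\frac12\|\nabla v\|^2$ absorbs the rest. Up to a constant multiple of the identity, $\mathfrak M$ is a convolution in $x_3$ with a Schwartz function at scale $\sqrt t$. So $\|[\mathfrak M,f]\|\le C\sqrt t\,\|\partial_3f\|_{L^\infty}$ for any function $f$. By \eqref{b1}, the commutator term is at most $C\Lambda^{-1}(\|\nabla v\|^2+t^{-1}\|v\|^2)$. For large $\Lambda$ we conclude that $\frac d{dt}\|v\|^2\le t^{-1}\|v\|^2$. As $\|v\|$ and $\|w\|$ are comparable, the claim follows.

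\step{Step 4: fixed point.} We solve \eqref{pert} with $(u^\circ,B^\circ)=(0,\tB)$ and the additional sources $\mathbb P(\tJ\times\tB)$ and $-R$. We work with axisymmetric divergence-free fields in $\cX^6_{3/4}$. Lemma \ref{lem:duh} applies, since $1/2<3/4$. We have $\nabla B_0\in L^2$, so $\|\tJ\times\tB\|_{5,t}\le C\|\nabla B_0\|$, and the first source lies in $\cY^6_1$. By \eqref{maps}, every term carries a positive power of $T$, except $R$ and the last term of \eqref{pert}. The bounds on these two do not involve $\nu$. By \eqref{res}, the Duhamel map is a contraction on a ball of radius $C\Lambda^{-1/4}$, if first $\Lambda$ is large and then $T$ is small. \done

By Sobolev's inequality, $u^*$ and $B^*$ are $3$-bounded, uniformly in $\Lambda$. We may assume that $T=4^{-n_0}\le1/\Lambda$. Let $U^*$ be the propagator of $\cL_{B^*}$, now acting on all fields.

\begin{proposition}\label{prop:lin}
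There is $\gamma\ge2$ such that the following holds for $\Lambda$ large, independently of $\nu$. The equation $\partial_tw=\cL_{B^*}w$ has a nonzero, real, divergence-free solution $w_1\in\cX^3_{\gamma-1/8}$, and
\begin{equation}\label{growth}
\|U^*(t,s)\|_{L^2\to L^2}\le C_\Lambda(t/s)^{\gamma+1/8}\qquad(0<s\le t\le T).
\end{equation}
\end{proposition}

\pf{Proof.} Let $t_n=4^{-n}$, $\mathcal D_nf=2^{-3n/2}f(2^{-n}\cdot)$ and $\cT_n=\mathcal D_nU^*(t_n,t_{n+1})\mathcal D_{n+1}^{-1}$. Thus $\cT_nw(1)=2^{3/2}w(2\,\cdot,4)$, where $w$ solves the equation linearized at $B^n(x,t)=B^*(2^{-n-1}x,4^{-n-1}t)$. Define $\cT$ in the same way, with $\bar B$ in place of $B^n$. We regard these as operators on $E(\R^3)$.

Let $\Lambda\to\infty$, with any $n\ge n_0(\Lambda)$. By \eqref{data} and Proposition \ref{prop:base}, $B^n$ is bounded in $W^{4,\infty}$ for $1\le t\le4$, and converges to $\bar B$ locally uniformly, together with its gradient. The energy estimates bound $w$ in $L^\infty(1,4;E)$, $\nabla w$ in $L^2(1,4;E)$ and $w(4)$ in $H^1$, in terms of $\|w(1)\|_E$. Weak limits solve the equation linearized at $\bar B$. So \eqref{dil} and Lemma \ref{lem:cpt} show that $\cT$ is compact, and that
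$$\sup_{n\ge n_0}\|\cT_n-\cT\|\to0\qquad\text{as }\Lambda\to\infty .$$

Integration in $x_3$ maps $E(\R^3)$ boundedly to $L^2(\R^2)$. It takes solutions of $\partial_tw=\cL_{\bar B}w$ to solutions independent of $x_3$. Let $f=w(x',1)\varphi(x_3)$, with $w$ from Proposition \ref{prop:planar}, $\varphi\in C_0^\infty$ and $\int\varphi=1$. Then $\int\cT^nf\,dx_3=(\sqrt2\lambda)^nw(\cdot,1)$. Hence the spectral radius of $\cT$ is $\varrho=4^\gamma$ with $\gamma\ge2$.

Let $\Pi$ be the spectral projection on the eigenvalues of modulus $\varrho$. It is real and has finite rank. For small $\delta>0$, there is an equivalent norm $|f|=\max(|\Pi f|,|f-\Pi f|)$ such that
$$|\cT f|\le(\varrho-4\delta)|f|\ \text{ on }\ker\Pi,\qquad(\varrho-\delta)|f|\le|\cT f|\le(\varrho+\delta)|f|\ \text{ on }\mathrm{ran}\,\Pi .$$
Take $\delta$ so small that $\varrho\pm2\delta\in[4^{\gamma-1/8},4^{\gamma+1/8}]$. Then take $\Lambda$ so large that $|\cT_n-\cT|\le\delta$. Each $\cT_n$ has norm at most $4^{\gamma+1/8}$. It preserves the cone $|f|=|\Pi f|$, and expands its elements by at least $4^{\gamma-1/8}$.

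For $N>n_0$, choose $f_N\neq0$ in $\mathrm{ran}\,\Pi$ and set $f_n=\cT_nf_{n+1}$ for $n_0\le n<N$. Normalize so that $|f_{n_0}|=1$. Then $|f_n|\le4^{(\gamma-1/8)(n_0-n)}$. Take weak limits as $N\to\infty$, along a diagonal subsequence. The equality $|\Pi f_{n_0}|=1$ survives, since $\Pi$ has finite rank. We obtain a nonzero solution with $\|w_1(t)\|=O(t^{\gamma-1/8})$. It lies in $\cX^3_{\gamma-1/8}$ by Lemma \ref{lem:duh}. Its divergence solves the heat equation with zero data, and so vanishes.

It remains to prove \eqref{growth}. By \eqref{b1} and Proposition \ref{prop:base}, there is $R_0=R_0(\Lambda)$ such that $J^*=\curl B^*$ satisfies $\sqrt t\,|J^*|\le1$ for $|x|\ge R_0\sqrt t$. Put $\mathcal Vw=-\curl(\mathbf 1_{|x|<R_0\sqrt t}\,J^*\times w)$. Let $w'$ solve $\partial_tw'=(\cL_{B^*}-\mathcal V)w'$ with $w'(s)=f$. The energy estimate gives $\|w'(t)\|\le(t/s)^{1/2}\|f\|$. The difference $w''=U^*(t,s)f-w'$ solves $\partial_tw''=\cL_{B^*}w''+\mathcal Vw'$ with zero data; we extend it by zero for $t<s$. After rescaling $[t_{n+1},t_n]$ to $[1,4]$, its source is the curl of an $L^2$ field supported in a fixed ball. The energy estimate in $E$ therefore gives, for $t_n>s$,
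$$|\mathcal D_nw''(t_n)|\le4^{\gamma+1/8}|\mathcal D_{n+1}w''(t_{n+1})|+C_\Lambda(t_n/s)^{1/2}\|f\| .$$
Iterating this inequality, and using the energy estimate between consecutive times $t_n$, proves \eqref{growth}. \done

\pf{Proof of Theorem \ref{thm:nu}.} Fix $\Lambda$ as in Propositions \ref{prop:base} and \ref{prop:lin}, and define $B_0$ by \eqref{data}. For $|\tau|\le1$, we solve \eqref{pert} around $(u^*,B^*)$ with $w=\tau w_1+w_2$ and $(v,w_2)$ in the unit ball of $\cX^3_{\gamma+1/4}$. Since $w_1\in\cX^3_{\gamma-1/8}$ and $\gamma\ge2$, \eqref{maps} shows that the right-hand sides are bounded and Lipschitz with values in $\cY^3_{\gamma+3/8}$. By \eqref{growth}, Lemma \ref{lem:duh} applies with $\sigma=\gamma+1/4$. So the Duhamel map has size and Lipschitz constant $O(T^{1/8})$, and it has a fixed point once $T$ is reduced. Set $(u^\tau,B^\tau)=(u^*+v,B^*+\tau w_1+w_2)$.

Suppose that two of these solutions, with different $\tau$, agree on $(0,T']$. Then $\|w_1(s)\|=O(s^{\gamma+1/4})$. Letting $s\to0$ in $w_1(t)=U^*(t,s)w_1(s)$ and using \eqref{growth} gives $w_1=0$, a contradiction.

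Both $u^\tau$ and $B^\tau-e^{t\Delta}B_0$ belong to $\cX^3_{3/4}$. Hence $u^\tau$, $B^\tau$ and $\sqrt t\,\nabla B^\tau$ are bounded, and the solutions are regular. Moreover, the $\dot H^s$ norms of these two fields are $O(t^{3/4-s/2})$ for $0\le s\le3$, while $B_0\in H^s$ for $s<3/2$ by \eqref{symb}. This gives the stated Sobolev regularity. The energy equality holds between positive times, and extends to $t=0$ by continuity in $L^2$. For electron MHD, omit $u^*$ and $v$ throughout. \done

\pf{Proof of Theorem \ref{thm:infl}.} We focus whistler waves along a large background field which is small in the critical norm. The use of dispersive focusing is familiar from \cite{BS}.

On divergence-free fields, the unitary group $e^{-s\partial_3\curl}$ has symbols $e^{\pm is\xi_3|\xi|}$. The Hessian of $\xi_3|\xi|$ at $e_3$ is $\mathrm{diag}(1,1,2)$. Let $F\neq0$ be real and divergence free, with $\hat F$ smooth and supported near $\pm e_3$. By stationary phase and interpolation with $L^2$, $\|e^{-s\partial_3\curl}F\|_{L^p}\to0$ as $|s|\to\infty$ if $p>2$. By duality, this norm tends to infinity if $p<2$.

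Put $\ell=\infty$ if $p>2$, and $\ell=p$ if $p<2$. We can then choose $s_0>0$ and $W(s)=e^{-s\partial_3\curl}W_0$ with $\|W_0\|_{L^p}$ as small, and $\|W(s_0)\|_{L^\ell}$ as large, as we wish. For $p>2$, take $W(s_0)$ to be a large multiple of $F$. For $p<2$, take $W_0$ to be a small multiple of $F$.

Let $\varphi$ be real and divergence free, with $\hat\varphi\in C_0^\infty(\R^3\setminus\{0\})$ and $\varphi(0)=e_3$. Define
$$G=\frac bN\sum_{j=1}^N\varphi(2^jx),\qquad B_0=G+W_0(\lambda x).$$
We choose $b$ large, then $N$ large, then $\lambda$ a large power of $2$. We have $G(0)=be_3$. The two Besov norms of $B_0$ are at most $C(bN^{1/q-1}+\|W_0\|_{L^p})$, which is small because $q>1$.

Write $(u,B)(x,t)=(U,\mathsf B)(\lambda x,b\lambda^2t)$ and $\mathsf B=G_\lambda+W+Z$, with $G_\lambda=G(\cdot/\lambda)$. Then $U(0)=Z(0)=0$, and
\begin{align*}
b\,\partial_sU&=\nu\Delta U+\lambda^{-1}\mathbb P\big((\curl\mathsf B)\times\mathsf B-U\cdot\nabla U\big),\\
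b\,\partial_sZ&=\Delta Z-\curl\big((\curl Z)\times\mathsf B+(\curl(G_\lambda+W))\times Z-\lambda^{-1}U\times\mathsf B\big)+\mathcal E,
\end{align*}
where
$$\mathcal E=\Delta(G_\lambda+W)-\curl\big((\curl G_\lambda)\times(G_\lambda+W)+(\curl W)\times(G_\lambda-be_3+W)\big).$$
As $\lambda\to\infty$, $G_\lambda$ is bounded and tends locally uniformly to $be_3$. Its derivatives tend to zero uniformly, and $\|\nabla^jG_\lambda\|=O(\lambda^{3/2-j})$. So $\mathcal E\to\Delta W-\curl((\curl W)\times W)$ in $H^3$, uniformly for $s\le s_0$.

Let $y=\|U\|_{H^3}^2+\|Z\|_{H^3}^2$, and suppose that $y\le1$. In the $H^3$ energy estimate, the top-order Hall term cancels. The remaining commutator involves only derivatives of $\mathsf B$, which are bounded independently of $b$ once $\lambda$ is large. The terms with the factor $\lambda^{-1}$ are bounded by $o(1)(1+\|\nabla Z\|_{H^3}^2)$ as $\lambda\to\infty$. Hence $y'\le C/b$, with $C$ depending only on $W_0$ and $s_0$. For large $b$, the solution therefore exists up to $s_0$, and $y(s_0)\le Cs_0/b$.

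Finally, choose a Schwartz field $\Phi$ with spectrum in a fixed annulus, such that $\|\Phi\|_{L^{\ell'}}\le C$ and $\langle W(s_0),\Phi\rangle\ge\frac12\|W(s_0)\|_{L^\ell}$. It depends only on $W(s_0)$. For large $\lambda$ we have $\langle G_\lambda,\Phi\rangle=0$, and for large $b$ the pairing $\langle Z(s_0),\Phi\rangle$ is small. Thus $\|\mathsf B(s_0)\|_{\dot B^{3/\ell}_{\ell,\infty}}\ge c\|W(s_0)\|_{L^\ell}$. This norm is scale invariant, and $\dot B^{3/p}_{p,\infty}$ embeds in $\dot B^0_{\infty,\infty}$. The theorem follows with $t=s_0/(b\lambda^2)$. \done

\end{document}
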